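\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,cite}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\ox}{\overline\xi}
\newcommand{\gopt}{\gamma_{\xi,\mathsf{opt}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp conditions for optimal stationary markings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B{\l}aszczyszyn and Hirsch gave sufficient conditions for the existence and the equivalence of intensity-optimal and locally optimal markings of a stationary point process. We prove existence without any continuity in the underlying point process, and we determine exactly which moments make local optimality imply intensity-optimality. If there is a neutral mark, none are needed. If there is a score difference majorant with a $p$th moment, and the stabilizing radii have a $q$th moment, then the implication holds in general precisely when $p\ge1$ or $\frac{d-1}{dp}+\frac1q\le1$. For red--blue matchings, we show that the two notions agree up to a linear tilt of the cost, whenever a matching of finite mean length exists. Finally, we prove that two independent Poisson processes in the plane have no stationary matching that locally minimizes the length. This answers a question of Holroyd.
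\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the optimization framework of B{\l}aszczyszyn and Hirsch \cite{BH}. Every point of a stationary point process in $\R^d$ is given a mark of our choice. It then earns a score, which is a covariant function of the marked configuration. For instance, the mark may say whether a grain is kept in a hard-core thinning, with the kept volume as the score. It may also point to the partner in a matching of red and blue points, with minus the edge length as the score.

As the total score is infinite, optimality can be understood in two ways. A stationary marking is
\begin{itemize}
\item \emph{intensity-optimal} if no stationary marking has a larger mean score per unit volume;
\item \emph{locally optimal} if no change of finitely many marks yields a net gain.
\end{itemize}
For lattice systems, the comparison of the two notions goes back to Schrader \cite{Schrader}. Hirsch and Last \cite{HL} carried it out for hard-core thinnings, and \cite{BH} for general scores. The three main theorems of \cite{BH} give existence under continuity assumptions, the passage from intensity-optimality to local optimality under stabilization, and the converse under additional moment conditions. They leave the following questions.
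\begin{enumerate}
\item \emph{How much regularity does existence require?}
\item \emph{Which moments does the equivalence require?}
\item \emph{What happens for matchings, to which the converse in \cite{BH} does not apply?}
\end{enumerate}

For question (1), upper semicontinuity in the chosen marks is enough, and the score may depend on the underlying process in any measurable way. For finite mark spaces and stabilizing scores, locally optimal markings exist without any integrability.

For question (2), \cite{BH} assumes a moment of order $p>1$ for a majorant of the scores, and a moment of order $dp/(p-1)$ for the stabilizing radii. We show that both assumptions can be deleted if there is a neutral mark. In the other case of \cite{BH}, that of a score difference majorant, $p=1$ suffices with no moment of the radii. For $p<1$, a moment of order $q$ of the radii suffices if and only if $\frac{d-1}{dp}+\frac1q\le1$.

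Question (3) contains a problem of Holroyd \cite[Question 3]{Holroyd}, which is taken up in \cite[Section 2.3.2]{BH}: do two independent Poisson processes in the plane have a stationary matching that locally minimizes the length? Such matchings exist for $d=1$ and $d\ge3$ \cite{Holroyd}. For powers of the length, see \cite{HJW}. Huesmann, Mattesini and Otto proved non-existence in the plane for the squared length \cite{HMO1}, and then for all powers larger than $1$ \cite{HMO2}. (The introduction of \cite{AG} also credits them with the length itself, but \cite[Theorem 1.3]{HMO2} excludes this case.) We prove non-existence for the length. Hence the finiteness of the optimal intensity, under which \cite{BH} obtains locally optimal markings, cannot be dispensed with. We also identify the locally optimal matchings when the optimal intensity is finite.

Several ideas are borrowed. Comparing two markings on a large cube is the strategy of \cite{HL,BH}, and our selection of a good cube is related to the selection of good spheres in \cite{BS}. Averaging translates of ground states is familiar from \cite{AW}. Linear tilts play the same role as in Mather's theory \cite{Mather}, and our stationary potentials resemble the Busemann functions of \cite{DH}. In the plane, we follow \cite{HMO1,HMO2} in playing ergodicity against the Ajtai--Koml\'os--Tusn\'ady theorem \cite{AKT}. Their harmonic approximation needs a power larger than $1$, and we use a truncated Kantorovich potential instead.

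Section \ref{modelSec} contains the definitions, the results and two examples. We prove the existence theorems in Section \ref{existSec}, the equivalence theorem and its sharpness in Section \ref{equivSec}, and the results on matchings in Section \ref{matchSec}.

\section{Model definition and main results}\label{modelSec}

\subsection{Definitions}
We use the setting of \cite{BH}. Let $\M,\M'$ be locally compact, second countable Hausdorff spaces. The \emph{base process} $\Phi$ is a simple stationary $\M$-marked point process in $\R^d$ with intensity $\la\in(0,\infty)$. We write $x\in\varphi$ for the locations of a realization $\varphi$, and $\Phi(B)$ for the number of locations in $B$. Sums over $x\in B$ run over these locations. Further, $Q_r=[-r/2,r/2]^d$, $B_r$ is the ball of radius $r$ around the origin $o$, and $S_z$ is the shift taking $z$ to $o$.

A \emph{marking} $\psi$ of $\varphi$ attaches a further mark $\psi(x)\in\M'$ to every $x\in\varphi$. The markings of a fixed $\varphi$ carry the product topology. A \emph{stationary marking} $\Psi$ of $\Phi$ is a stationary $(\M\times\M')$-marked process whose projection has the law of $\Phi$. We couple any two stationary markings by giving them the same base process and making them conditionally independent given it. They are then jointly stationary. Palm probability and expectation are denoted by $\P^0$ and $\E^0$.

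A \emph{score function} $\xi$ is a measurable function of marked configurations with a point at $o$. Its values lie either in $[0,\infty)\cup\{-\infty\}$ or in $[-\infty,0]$. The score of $x$ is $\xi_x(\psi)=\xi(S_x\psi)$, and $\psi$ is \emph{admissible} if all scores are finite.

\subsubsection{Intensity-optimal marking}
Put $\gamma_\xi(\Psi)=\la\E^0[\xi(\Psi)]$ if $\Psi$ is almost surely admissible, and $\gamma_\xi(\Psi)=-\infty$ otherwise. Let $\gopt$ be the supremum over all stationary markings. Those attaining it are \emph{intensity-optimal}.

\subsubsection{Locally optimal marking}
With the convention $(-\infty)-(-\infty)=0$, put
$$\psi'\Delta_x\psi=\xi_x(\psi')-\xi_x(\psi),\qquad \psi'\Delta\psi=\sum_{x\in\varphi}\psi'\Delta_x\psi .$$
An admissible marking $\psi$ is \emph{locally optimal} if $\psi'\Delta\psi\le0$ whenever $\psi'$ differs from $\psi$ at finitely many points and $\sum_x(\psi'\Delta_x\psi)_+<\infty$. (Admissibility is tacitly assumed in \cite{BH}.) A stationary marking is locally optimal if this holds almost surely.

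\subsubsection{Stabilization, neutral marks and majorants}
The following properties are required for $\P^0$-almost every $\varphi$. They then hold almost surely at every point of $\Phi$.

Let $R^\e(\psi)<\infty$, $\e>0$, be measurable functions depending only on $\varphi$ and $\psi(o)$. They are \emph{internally and externally stabilizing radii} if
\begin{align}
|\psi'\Delta_o\psi|&\le\e &&\text{whenever $\psi'=\psi$ on $Q_{R^\e(\psi)}$},\label{int}\\
\sum_{x\notin Q_{R^\e(\psi)}}|\psi'\Delta_x\psi|&\le\e &&\text{whenever $\psi'=\psi$ off $o$}.\label{ext0}
\end{align}
Suppose that $\psi,\psi'$ differ only on a finite set $D$. Changing one mark at a time, we obtain from \eqref{ext0} that
\begin{equation}\label{ext}
\sum_{x\notin A}|\psi'\Delta_x\psi|\le\e\,\#D\qquad\text{if }A\supset\bigcup_{y\in D}\big(y+Q_{R^\e(S_y\psi')}\big).
\end{equation}
In particular, the summability requirement in the definition of local optimality is then automatic.

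A mark is \emph{neutral} if a point carrying it always has a non-negative score, and giving it to a point never lowers the score of another point. A finite measurable function $\ox\ge0$ of the base configuration is a \emph{score difference majorant} if
\begin{equation}\label{maj}
|\chi\Delta_x\psi|\le\ox_x:=\ox(S_x\varphi),\qquad x\in\varphi\cap B,
\end{equation}
whenever $\psi,\psi'$ are admissible, $B$ is a Borel set, and $\chi$ equals $\psi$ on $B$ and $\psi'$ off $B$.

\subsection{Results}
We begin with existence. Stationary markings $\Psi_n$ form a \emph{maximizing sequence} if $\gamma_\xi(\Psi_n)\to\gopt$. The sequence is \emph{$\M'$-tight} if the Palm laws of $\Psi_n(o)$ are tight.

\begin{theorem}[Existence of intensity-optimal markings]\label{existThm}
Assume the following.
\begin{enumerate}
\item[{\bf(U)}] For every stationary marking $\Psi$, $\P^0$-almost surely, $\limsup_n\xi(\psi_n)\le\xi(\Psi)$ for all admissible markings $\psi_n$ of $\Phi$ that converge to $\Psi$ in the product topology.
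\item[{\bf(M)}] There is $m\ge0$ with $\E^0[m(\Phi)]<\infty$ such that $\xi(\psi)\le m(\varphi)$ for all admissible markings $\psi$ of $\P^0$-almost every $\varphi$.
\end{enumerate}
Then an intensity-optimal marking exists if and only if some maximizing sequence is $\M'$-tight.
\end{theorem}

This contains \cite[Theorem 2.1]{BH}, which has three hypotheses. The first is that $\xi$ is vaguely upper semicontinuous or that the admissible markings form a vaguely closed set. The second is that, on admissible markings, $\xi$ is the decreasing limit of functions $\xi^{(\e)}$ that have integrable majorants and are vaguely continuous $\P^0$-almost surely under every stationary marking. The third is tightness of all superlevel sets of $\gamma_\xi$. The second hypothesis gives {\bf(M)}. It also gives {\bf(U)} at admissible limits, since $\limsup_n\xi(\psi_n)\le\xi^{(\e)}(\Psi)$. The first gives {\bf(U)} at the other limits. In contrast, {\bf(U)} never compares different base configurations, and it involves no approximation.

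Our second existence result allows $\gopt=\pm\infty$.

\begin{theorem}[Existence of locally optimal markings]\label{existLocThm}
Let $\M'$ be finite, and let $\xi$ admit internally and externally stabilizing radii. If almost every realization of $\Phi$ has an admissible marking, then a locally optimal stationary marking exists.
\end{theorem}

We turn to equivalence. By \cite[Theorem 2.2]{BH}, intensity-optimal markings are locally optimal if $\xi$ admits internally and externally stabilizing radii and $\gopt$ is finite. That theorem involves no further moments, and we do not improve it. Our main result is the converse.

\begin{theorem}[From locally to intensity-optimal]\label{equivThm}
Let $\xi$ admit internally and externally stabilizing radii $R^\e$. Assume one of the following.
\begin{enumerate}
\item $\xi$ takes values in $[0,\infty)\cup\{-\infty\}$ and has a neutral mark.
\item $\xi\le0$ has a score difference majorant with $\E^0[\ox]<\infty$.
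\item $\xi\le0$ has a score difference majorant with $\E^0[\ox^{\,p}]<\infty$, and $R^\e(\Psi)\in L^q(\P^0)$ for all $\e>0$ and all admissible stationary $\Psi$, where $p\in(0,1)$ and $q\in(0,\infty]$ satisfy
\begin{equation}\label{range}
\frac{d-1}{dp}+\frac1q\le1 .
\end{equation}
\end{enumerate}
Then every locally optimal stationary marking is intensity-optimal. If $\gopt$ is finite, the two notions therefore coincide.
\end{theorem}

Cases (1) and (2) contain the two cases of \cite[Theorem 2.3]{BH}, which require in addition a majorant in $L^p$ for some $p>1$ and radii in $L^{dp/(p-1)}$. The next result shows that no exponents are missing.

\begin{theorem}[Sharpness]\label{sharpThm}
Let $d\ge1$, and let $p\in(0,1)$, $q\in(0,\infty]$ violate \eqref{range}. There are a base process and a finite score function, with $\M'=\{0,1\}$, that satisfy all other assumptions of Theorem \ref{equivThm}(3) and have a locally optimal stationary marking that is not intensity-optimal.
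\end{theorem}

For bounded radii and $d\ge2$, the critical moment of the majorant is thus $(d-1)/d$. Section \ref{sharpSec} also shows that neither \eqref{int}, nor \eqref{ext0}, nor the majorant can be omitted.

\subsection{Examples}

\subsubsection{Hard-core thinnings}
Let the base marks be compact grains, each of which meets only finitely many others. Give every grain a finite non-negative weight, which may be any measurable covariant function of $\Phi$. A deleted grain scores $0$. A kept grain scores its weight, or $-\infty$ if it overlaps another kept grain. Deletion is a neutral mark, and any cube containing the germs of all neighbours gives a stabilizing radius. By Theorems \ref{existLocThm} and \ref{equivThm}, locally optimal thinnings exist, and all of them are intensity-optimal.

No moment condition is involved. For the volume in a Boolean model of balls, \cite[Theorem 3]{HL} needs a moment of order $2d$ of the radius. We only need the moment of order $d$, which makes the model locally finite.

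\subsubsection{Minimal matchings}
Let $\M$ consist of the colours red and blue, and let $\M'=\R^d$. A red point $x$ and a blue point $y$ form an \emph{edge} $(x,y)$ of $\psi$ if $\psi(x)=y-x=-\psi(y)$. For $a\in\R^d$ with $|a|\le1$, put
$$c_a(z)=|z|-a\cdot z\ge0 .$$
The \emph{tilted score} $\xi^a$ equals $-c_a(y-x)$ at both ends of an edge $(x,y)$, and $-\infty$ at points that lie in no edge. The admissible markings are the perfect matchings, and $\xi^0$ is the score of \cite[Section 2.3.2]{BH}.

Rematching finitely many edges does not change the sum of their vectors $y-x$. So local optimality is the same for all $a$: no finite rematching shortens the total length. Such matchings are called \emph{minimal} in \cite{Holroyd}.

\begin{theorem}[Optimality criteria for matchings]\label{tiltThm}
Assume that $\Phi$ has a stationary matching of finite mean edge length. An ergodic stationary matching is locally optimal if and only if it is intensity-optimal for $\xi^a$ for some $|a|\le1$. In that case, its mean edge length is finite or all its edges are parallel.
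\end{theorem}

\begin{theorem}[Poisson matchings]\label{poissonThm}
Let the red and blue points be independent Poisson processes of equal intensity.
\begin{enumerate}
\item For $d=2$, there is no locally optimal stationary matching.
\item For $d\ge3$, every ergodic locally optimal stationary matching has finite mean edge length. There are locally optimal stationary matchings of arbitrarily large finite mean edge length, so not all of them are intensity-optimal for $\xi^0$.
\end{enumerate}
\end{theorem}

Together with \cite[Theorem 2]{Holroyd}, this shows that a stationary minimal Poisson matching exists if and only if $d\ne2$. We do not settle whether the plane carries a stationary non-crossing matching or a non-stationary minimal one \cite[Questions 1 and 4]{Holroyd}.

\section{Proof of existence of optimal markings}\label{existSec}

Both existence theorems rest on a compactness lemma in which the law of the base process is kept fixed. Its proof is given at the end of the section. Enumerate the points of each configuration measurably. A marking is then a pair consisting of $\varphi$ and an element of the Polish space $(\M')^{\mathbb N}$. For $\varphi=\emptyset$ we use a fixed dummy sequence. Measurability in $\varphi$ refers to the completed law of $\Phi$.

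\begin{lemma}[Limits of markings]\label{limitLem}
Let $\Psi_n$ be random markings of $\Phi$. Assume that, for each $i$, the marks of the $i$th point are tight in $n$. Assume also that, for each $z$, the total variation distance between the laws of $\Psi_n$ and $S_z\Psi_n$ tends to $0$. Then there is a stationary marking $\Psi$ such that, along a subsequence,
\begin{equation}\label{limsup}
\limsup_n\E[F(\Psi_n)]\le\E[F(\Psi)]
\end{equation}
for every measurable $F$ that is upper semicontinuous in the marks and bounded above by an integrable function of the base configuration.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{existThm}]
An intensity-optimal marking is itself a constant, hence tight, maximizing sequence. Conversely, let $\Psi_n$ be an $\M'$-tight maximizing sequence. We may assume that $\gopt>-\infty$ and that all $\Psi_n$ are admissible. For compact $K\subset\M'$, the probability that the $i$th point has its mark outside $K$ is at most
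$$\P(\text{the $i$th point lies outside }Q_r)+\la r^d\,\P^0(\Psi_n(o)\notin K).$$
Thus Lemma \ref{limitLem} applies and gives a stationary marking $\Psi$.

Put $F(\psi)=\sum_{x\in Q_1}\xi_x(\psi)$. Let $F^*(\psi)$ be the infimum, over the sets $U\ni\psi$ of a countable base of $(\M')^{\mathbb N}$, of the supremum of $F$ over the admissible markings of $\varphi$ in $U$. By the measurable projection theorem, $F^*$ is measurable. It is upper semicontinuous in the marks, and $F^*\ge F$ on admissible markings. By {\bf(M)}, it is bounded above by $\sum_{x\in Q_1}m(S_x\varphi)$. By {\bf(U)}, $F^*(\Psi)\le F(\Psi)$ almost surely. Hence
$$\gamma_\xi(\Psi)\ge\E[F^*(\Psi)]\ge\limsup_n\E[F^*(\Psi_n)]\ge\lim_n\gamma_\xi(\Psi_n)=\gopt.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{existLocThm}]
Fix a typical realization $\varphi$. By \eqref{int}, each $\xi_x$ is continuous in the marks, and $\{\xi_x=-\infty\}$ is open and closed. So the set $\mathcal A$ of admissible markings is compact.

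For finite $D\subset\varphi$ and $\mu\in(\M')^D$, let $\psi^\mu$ be $\psi$ with its marks on $D$ replaced by $\mu$. By \eqref{ext}, the tails of the series $\psi^\mu\Delta\psi$ are small uniformly in $\psi$. Hence $\psi\mapsto\psi^\mu\Delta\psi$ is continuous from $\mathcal A$ to $[-\infty,\infty)$, and the locally optimal markings form a closed set.

This set is not empty. Indeed, fix $\psi_0\in\mathcal A$, and let $\psi_n$ maximize $\psi\Delta\psi_0$ among the finitely many markings equal to $\psi_0$ off $Q_n$. Then $\psi_n\in\mathcal A$, and $\psi_n^\mu\Delta\psi_n\le0$ once $D\subset Q_n$. Every accumulation point of $(\psi_n)$ is therefore locally optimal.

Local optimality consists of countably many measurable conditions. By measurable selection, there is a locally optimal random marking $\Psi_0$ of $\Phi$, not necessarily stationary. Let $U_n$ be uniform on $Q_n$ and independent of $\Psi_0$. Lemma \ref{limitLem} applies to $S_{U_n}\Psi_0$. Taking for $F$ the indicator of local optimality shows that the limit is locally optimal.
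\end{proof}

\begin{proof}[Proof of Lemma \ref{limitLem}]
We use Prokhorov's theorem for Young measures \cite{Balder,Valadier}, which states the following. Let $(\Omega,P)$ be a probability space and $E$ a Polish space. Let $\nu_n$ be probability measures on $\Omega\times E$ with first marginal $P$ and tight second marginals. Then there is $\nu$ with first marginal $P$ such that, along a subsequence, $\liminf_n\int G\,d\nu_n\ge\int G\,d\nu$ for every jointly measurable $G\colon\Omega\times E\to[0,\infty]$ that is lower semicontinuous in the second variable.

Apply this with $P$ the law of $\Phi$ and $E=(\M')^{\mathbb N}$. Taking for $G$ the upper bound of $F$ minus $F$ gives \eqref{limsup}. If $F$ is bounded and continuous in the marks, then $\E[F(\Psi_n)]\to\E[F(\Psi)]$. The same holds for $F\circ S_z$, because a shift only permutes the marks, in a way that depends measurably on $\varphi$. Hence $\E[F(S_z\Psi)]=\E[F(\Psi)]$. Such functions determine the law, so $\Psi$ is stationary.
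\end{proof}

\section{Proof of equivalence of optimality criteria}\label{equivSec}

\subsection{From local optimality to intensity-optimality}
Let $\Psi$ be locally optimal, and let $\Psi'$ be a stationary marking with $\gamma_\xi(\Psi')>-\infty$. We must show that $\gamma_\xi(\Psi)\ge\gamma_\xi(\Psi')$. Fix $\e>0$ and put
$$R_x=R^\e(S_x\Psi)\vee R^\e(S_x\Psi').$$
In the first two cases we insert marks of $\Psi'$ only at points with $R_x\le L$. This is why no moment of the radii is needed.

\begin{proof}[Proof of Theorem \ref{equivThm}, neutral mark]
Let $G$ be the set of points $y\in Q_r$ with $R_y\le L$. Let $\chi^\circ$ arise from $\Psi$ by making all marks in $Q_{r+L}$ neutral. Let $\chi$ arise from $\chi^\circ$ by inserting the marks of $\Psi'$ on $G$. We bound the scores of $\chi$ from below.

Let $y\in G$. If we gave all points of $y+Q_L$ their marks from $\Psi'$, then $y$ would score at least $\xi_y(\Psi')-\e$, by \eqref{int}. We return to $\chi$ by making finitely many marks other than that of $y$ neutral. Hence $\xi_y(\chi)\ge\xi_y(\Psi')-\e$.

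The other points of $Q_{r+L}$ are neutral, so their scores are non-negative. For $x\notin Q_{r+L}$ we have $\xi_x(\chi^\circ)\ge\xi_x(\Psi)$, and \eqref{ext} gives $\sum_{x\notin Q_{r+L}}|\chi\Delta_x\chi^\circ|\le\e\,\#G$. Since $\chi\Delta\Psi\le0$, it follows that
$$\sum_{x\in Q_{r+L}}\xi_x(\Psi)\ge\sum_{y\in G}\big(\xi_y(\Psi')-2\e\big).$$
Take expectations, divide by $r^d$ and let $r\to\infty$. This gives
$$\gamma_\xi(\Psi)\ge\la\E^0[\xi(\Psi');\,R_o\le L]-2\e\la .$$
Now let $L\to\infty$, using monotone convergence, and then $\e\to0$.
\end{proof}

In the remaining cases $\xi\le0$. Put $\delta_x=\Psi'\Delta_x\Psi$. Since $\delta_o\ge\xi(\Psi')$, the negative part of $\delta_o$ is $\P^0$-integrable. It suffices to prove that $\E^0[\delta_o]\le0$.

Suppose that $\chi$ equals $\Psi'$ on a finite set $G$ and $\Psi$ elsewhere. Write
$$\chi\Delta_x\Psi=\delta_x\one\{x\in G\}+\eta_x .$$
By \eqref{maj}, applied to $G$ and to its complement, we always have $|\eta_x|\le\ox_x$. By \eqref{int}, we have $|\eta_x|\le\e$ if the points of $x+Q_{R_x}$ lie all in $G$ or all outside $G$.

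\begin{proof}[Proof of Theorem \ref{equivThm}, integrable majorant]
Call $x$ \emph{good} if $R_x\le L$ and $\delta_x\le L$. Call it \emph{exposed} if some point of $x+Q_{R_x}$, possibly $x$ itself, is not good. Since $Q_{R_o}$ contains finitely many points, $\P^0(o\text{ is exposed})\to0$ as $L\to\infty$.

Let $G$ be the set of good points in $Q_r$. Then $|\eta_x|\le\e$ for all $x\in Q_{r-L}$ that are not exposed. By \eqref{ext}, $\sum_{x\notin Q_{r+L}}|\eta_x|\le\e\,\#G$. Local optimality now gives
$$\sum_{x\in G}\delta_x\le2\e\Phi(Q_r)+\sum_{x\in Q_r}\ox_x\one\{x\text{ is exposed}\}+\sum_{x\in Q_{r+L}\setminus Q_{r-L}}\ox_x .$$
Take expectations, divide by $\la r^d$ and let $r\to\infty$. We obtain
$$\E^0[\delta_o;\,o\text{ is good}]\le2\e+\E^0[\ox;\,o\text{ is exposed}].$$
As $L\to\infty$, the left side tends to $\E^0[\delta_o]$ and the last term tends to $0$. Finally, let $\e\to0$.
\end{proof}

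\begin{proof}[Proof of Theorem \ref{equivThm}, $p<1$]
Put $\theta=(d-1)/d$. Condition \eqref{range} and $p<1$ imply $q\ge d$. Together with H\"older's inequality, this gives
\begin{equation}\label{joint}
\E^0[R_o^d]<\infty,\qquad\E^0[\ox^{\,\theta}R_o]<\infty,
\end{equation}
where $\ox^{\,0}=1$. Let $r$ be an integer, and let $T$ be uniform on $[r,2r]$ and independent of everything else. We take for $G$ the set of all points in $Q_T$.

Let $E_r$ be the event that $R_x\le r$ for all $x\in Q_{2r}$. By \eqref{joint}, $\P(E_r^c)\le\la(2r)^d\P^0(R_o>r)\to0$. On $E_r$, \eqref{ext} gives $\sum_{x\notin Q_{3r}}|\eta_x|\le\e\Phi(Q_{2r})$. Moreover, $|\eta_x|\le\e$ unless $I_x=1$, where
$$I_x=\one\big\{\big|T-2|x|_\infty\big|\le R_x\big\}.$$
Hence, on $E_r$, local optimality yields
\begin{equation}\label{cut}
\sum_{x\in Q_T}\delta_x\le2\e\Phi(Q_{3r})+Z_r,\qquad Z_r=\sum_{x\in Q_{3r}}\ox_xI_x .
\end{equation}

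We claim that $r^{-d}Z_r\to0$ in probability. Given $\Psi$ and $\Psi'$, the probability of $I_x=1$ is at most $2R_x/r$. Write $Z_r=Z_r'+Z_r''$, where $Z_r'$ collects the terms with $\ox_x\le b$. For fixed $b$ we have $\E[Z_r']=O(r^{d-1})$. For $Z_r''$ we use the subadditivity of $t\mapsto t^\theta$, or a union bound if $d=1$. Since $d\theta=d-1$, for every $\tau>0$,
$$\P(Z_r''>\tau r^d)\le\tau^{-\theta}r^{1-d}\,\E\Big[\sum_{x\in Q_{3r}}\ox_x^{\,\theta}\one\{\ox_x>b\}I_x\Big]\le2\cdot3^d\la\tau^{-\theta}\,\E^0[\ox^{\,\theta}R_o;\,\ox>b].$$
By \eqref{joint}, the right side tends to $0$ as $b\to\infty$. This proves the claim.

Now fix $L>0$ and put
$$X_r=T^{-d}\Big(\sum_{x\in Q_T}(\delta_x\wedge L)-2\e\Phi(Q_{3r})\Big).$$
By \eqref{cut} and the claim, $(X_r)_+\to0$ in probability. Moreover, $|X_r|\le r^{-d}\sum_{x\in Q_{3r}}(|\delta_x\wedge L|+2\e)$. Splitting $Q_{3r}$ into unit cubes shows that this bound is $3^d$ times an average of identically distributed integrable variables. So $(X_r)$ is uniformly integrable, and $\limsup_r\E[X_r]\le0$. Therefore $\E^0[\delta_o\wedge L]\le2\cdot3^d\e$. Let $L\to\infty$ and $\e\to0$.
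\end{proof}

\subsection{Sharpness of the conditions}\label{sharpSec}
The idea is to tie every site to infinity by bonds so strong that no finite set gains from changing its marks.

\begin{proof}[Proof of Theorem \ref{sharpThm}]
We first choose $\sigma\in[0,1)$. If $dp<d-1$, take $\sigma=0$. Otherwise $\sigma_0=dp-d+1$ lies in $[0,1)$, and the failure of \eqref{range} means that $q<\infty$ and $q\sigma_0<dp$. We then take $\sigma$ slightly larger than $\sigma_0$. With $\alpha=d-1+\sigma$, in both cases
\begin{equation}\label{sigma}
dp<\alpha,\qquad\text{and}\qquad\sigma=0\ \text{ or }\ q\sigma<\alpha .
\end{equation}

Take nested partitions of $\Z^d$ into cubes of side $2^k$, $k\ge0$, the partition of level $k$ being uniformly shifted. The \emph{corner} of a cube is its coordinatewise smallest site. If $C$ has level $k$, its corner differs from that of its parent cube by $2^ke$ with $e\in\{0,1\}^d$. If $e\ne0$, join the two corners by a straight chain of $2^k/s_k$ \emph{bonds}, each with step $-s_ke$, where $s_k=2^{\lfloor\sigma k\rfloor}$. The chain lies in the parent cube. Each of its bonds has level $k$ and weight $2^{dk}=\#C$. Bonds of different chains are counted separately.

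A cube of level $k+1$ contains at most $2^d$ chains of level $k$, each with at most $2^{k+1}/s_k$ sites. A given site therefore lies on a bond of level $k$ with probability at most $4\cdot2^{-\alpha k}$. Let $K$ be the highest level of a bond at this site, with $K=0$ if there is none. Then $K$ is finite, and $\E[2^{tK}]<\infty$ for all $t<\alpha$.

Let $\Phi$ be $\Z^d$ translated by an independent uniform vector in $[0,1]^d$. The base mark of a site is the finite list of its bonds, so that $\M$ is countable. Writing $w_b$ for the weight of the bond $b$, put
$$\xi_x(\psi)=\psi(x)-1-\sum_{\text{bonds }b=(x,y)\text{ starting at }x}w_b\,|\psi(x)-\psi(y)| .$$
Then $R^\e=2s_K$ is internally and externally stabilizing, and $\ox=2^{d+1}2^{dK}$ is a score difference majorant. By \eqref{sigma}, $\E^0[\ox^{\,p}]<\infty$ and $R^\e\in L^q(\P^0)$.

The constant marking $1$ has $\xi$-intensity $0$, and the constant marking $0$ has $\xi$-intensity $-1$. We show that the latter is locally optimal. From each site, follow the chains through the corners of the successive cubes containing it. Almost surely, all these routes go to infinity. A bond $b$ is used by exactly $w_b$ routes. Now change the marks on a finite set $A$ to $1$. Every route from $A$ uses a bond with exactly one end in $A$, so these bonds have total weight at least $\#A$. This loss cancels the gain $\#A$.
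\end{proof}

The other hypotheses of Theorem \ref{equivThm}(2) are needed as well. On the randomly translated lattice with $\M'=\{0,1\}$, consider the following scores.
\begin{enumerate}
\item $\xi=\psi(o)-1$ if all nearest neighbours of $o$ carry the mark $\psi(o)$, and $\xi=-\infty$ otherwise. The radii are bounded, but there is no majorant.
\item $\xi=-\psi(o)-2\cdot\one\{\psi\text{ has infinitely many zeros}\}$. This score is bounded and satisfies \eqref{ext0}, but not \eqref{int}.
\item $\xi=\psi(o)-1-1/\inf\{|x|:\psi(x)\ne\psi(o)\}$. This score is bounded and satisfies \eqref{int}, but not \eqref{ext0}.
\end{enumerate}
In each case the constant marking $0$ is locally optimal, and the constant marking $1$ has a larger intensity. In (3), this is because every finite change has total score difference $-\infty$.

\section{Proof of the results on matchings}\label{matchSec}

For a stationary matching $\Psi$, let $C_a(\Psi)$ be the expected $c_a$-cost of the edge at the typical red point. Then $\gamma_{\xi^a}(\Psi)=-\la C_a(\Psi)$, and $C_0$ is the mean edge length.

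\subsection{Stationary potentials}
Both theorems rely on a Kantorovich potential with stationary increments.

\begin{lemma}[Stationary potential]\label{potLem}
Let $\Psi$ be an ergodic locally optimal stationary matching. There are a random $1$-Lipschitz function $u\colon\R^d\to\R$ with $u(o)=0$ and a deterministic vector $a$ with $|a|\le1$ such that the following hold almost surely.
\begin{enumerate}
\item $u(y)-u(x)=|y-x|$ for every edge $(x,y)$.
\item $v(z):=u(z)-a\cdot z$ is $o(|z|)$ as $|z|\to\infty$.
\item If $|a|=1$, then $c_a(y-x)=0$ for every edge $(x,y)$.
\end{enumerate}
Moreover, the law of $(\Psi,u)$ is invariant under the maps $(\psi,u)\mapsto(S_z\psi,\,u(z+\cdot)-u(z))$.
\end{lemma}

\begin{proof}
Call a $1$-Lipschitz function a \emph{potential} if it vanishes at $o$ and satisfies (1). We first construct one by Rockafellar's method \cite{Rock}. Let $u_0(z)$ be the infimum of
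$$|y_1|+\sum_{i=1}^{n-1}|y_{i+1}-x_i|+|z-x_n|-\sum_{i=1}^n|y_i-x_i|$$
over all finite sequences of edges $(x_i,y_i)$, the empty sequence contributing $|z|$. With $y_{n+1}=y_1$, local optimality gives $\sum_{i\le n}|y_{i+1}-x_i|\ge\sum_{i\le n}|y_i-x_i|$. If edges are repeated, this follows by splitting the cycle into simple ones. Hence $u_0(z)\ge-|z|$. So $u_0$ is finite and $1$-Lipschitz, and $u_0(o)=0$. Appending an edge $(x,y)$ to a sequence shows that $u_0(x)\le u_0(y)-|y-x|$. Thus $u_0$ is a potential, and it depends measurably on $\Psi$.

Next we make the choice covariant. Let $\mathcal K$ be the set of families $(u(z))_{z\in\R^d}$ in $L^2$ of the law of $\Psi$ such that $u(o)=0$ and, for all $z,z'$, almost surely,
$$\sup_{\text{edges }(x,y)}\big(|y-x|-|z-x|-|z'-y|\big)\le u(z')-u(z)\le|z'-z| .$$
Every measurable choice of a potential belongs to $\mathcal K$. Conversely, extending from rational $z$ shows that every element of $\mathcal K$ has a version that is a potential. The set $\mathcal K$ is non-empty and convex, and it is compact in the product of the weak topologies. The maps
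$$(T_wu)(\psi,z)=u(S_w\psi,z-w)-u(S_w\psi,-w),\qquad w\in\R^d,$$
are continuous, affine and commuting, and they preserve $\mathcal K$. By the Markov--Kakutani theorem, they have a common fixed point $u$. For this $u$, the law of $(\Psi,u)$ is invariant. It is also ergodic, because $u$ is a function of $\Psi$.

The function $z\mapsto\E[u(z)]$ is additive and $1$-Lipschitz. So it equals $a\cdot z$ for some $|a|\le1$. For fixed $z$, Birkhoff's theorem shows that $u(nz)/n$ converges almost surely and in $L^1$. The limit is invariant under all shifts, since $|u(w+nz)-u(w)-u(nz)|\le2|w|$. Hence it equals $a\cdot z$. By equicontinuity, the convergence is uniform on the unit ball, which proves (2).

Finally, let $|a|=1$ and $t>0$. The increment $u(z+ta)-u(z)$ is at most $t$ and has mean $t$. By continuity, it almost surely equals $t$ for all $z$ and $t$. For an edge $(x,y)$, we get
$$|y-x|=u(y+ta)-u(x)-t\le|y-x+ta|-t\longrightarrow a\cdot(y-x)\qquad(t\to\infty).$$
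This proves (3).
\end{proof}

\subsection{Finite optimal intensity}

\begin{proof}[Proof of Theorem \ref{tiltThm}]
Since $0\le C_a\le2C_0$, the optimal intensity of each $\xi^a$ is finite. Let $\Psi$ be a stationary matching with $C_a(\Psi)<\infty$ that is not locally optimal. As in \cite{Holroyd}, take an independent, uniformly shifted grid of mesh $t$. In each cell, rematch the edges contained in the cell in the shortest way. For large $t$ this strictly lowers $C_a$. Hence every matching that is intensity-optimal for $\xi^a$ is locally optimal. This part does not use ergodicity.

Conversely, let $\Psi$ be ergodic and locally optimal, and take $u,v,a$ from Lemma \ref{potLem}. If $|a|=1$, then $C_a(\Psi)=0$. So $\Psi$ is intensity-optimal for $\xi^a$, and all edges are parallel.

Suppose that $\kappa=1-|a|>0$, and let $\Psi'$ be a stationary matching with $C_a(\Psi')<\infty$. We work under the Palm measure of the red points. Put $x_0=o$. Let $y_j$ be the $\Psi'$-partner of $x_j$, and let $x_{j+1}$ be the $\Psi$-partner of $y_j$. The map $x_j\mapsto x_{j+1}$ is a covariant bijection of the red points, and therefore preserves the Palm measure \cite{HevLast}. Hence
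$$A_n=\sum_{j<n}c_a(y_j-x_{j+1}),\qquad A_n'=\sum_{j<n}c_a(y_j-x_j)$$
are partial sums of non-negative stationary sequences with means $C_a(\Psi)$ and $C_a(\Psi')$. By Lemma \ref{potLem}(1) and the Lipschitz property,
$$v(y_j)-v(x_{j+1})=c_a(y_j-x_{j+1}),\qquad v(y_j)-v(x_j)\le c_a(y_j-x_j).$$
Subtracting and summing gives $A_n\le A_n'-v(x_n)$.

Since $c_a(z)\ge\kappa|z|$, we also have $\kappa|x_n|\le A_n+A_n'$. By Lemma \ref{potLem}(2), for each $\e\in(0,1)$ there is a finite random $K_\e$ with $|v(z)|\le\e\kappa|z|+K_\e$ for all $z$. Therefore
$$(1-\e)A_n\le(1+\e)A_n'+K_\e .$$
Divide by $n$, apply Birkhoff's theorem for non-negative sequences, take expectations and let $\e\to0$. We obtain $C_a(\Psi)\le C_a(\Psi')$. So $\Psi$ is intensity-optimal for $\xi^a$, and $C_0(\Psi)\le C_a(\Psi)/\kappa<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poissonThm}(2)]
For $d\ge3$, there is a stationary matching of finite mean edge length \cite[Theorem 1]{HPPS}. Almost surely, no two pairs of Poisson points span parallel segments. The first assertion thus follows from Theorem \ref{tiltThm}.

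Fix a unit vector $e$. Translating the blue process by $te$ preserves the law of $\Phi$. It turns a matching with integrable typical edge vector $Z$ into one with edge vector $Z+te$. We have $c_e(Z+te)\le2|Z|$, and $c_e(Z+te)\to0$ as $t\to\infty$. So $C_e$ has infimum $0$ over the matchings of finite mean length. Since $C_{se}=(1-s)C_0+sC_e$, it follows that $\inf C_{se}\to0$ as $s\uparrow1$.

For $s\in(0,1)$, Theorem \ref{existThm} applies to $\xi^{se}$. Indeed, {\bf(M)} is trivial. Condition {\bf(U)} holds because, along a convergent sequence of matchings of $\varphi$, each point eventually keeps the same partner. Tightness follows from $(1-s)C_0\le C_{se}$. Let $\Psi_s$ be intensity-optimal for $\xi^{se}$. It has finite mean length, and it is locally optimal by the first part of the preceding proof. Moreover, $C_e(\Psi_s)\le C_{se}(\Psi_s)/s\to0$.

Under the red Palm measure, the minimum of $c_e(y)$ over the blue points $y\in B_K$ is almost surely positive, and its law does not depend on $s$. Hence, for every $K$, the probability that the typical edge of $\Psi_s$ has length at most $K$ tends to $0$. Thus $C_0(\Psi_s)\to\infty$.
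\end{proof}

\subsection{The planar Poisson process}
Let $d=2$. For a bounded function $f$ with bounded support, put
$$W(f)=\sum_{y\text{ blue}}f(y)-\sum_{x\text{ red}}f(x).$$
For deterministic $f$, we have $\E[W(f)]=0$ and $\E|W(f)|^2=\la\int|f|^2$. We write $O_\P(r^2)$ for quantities that are tight after division by $r^2$. The following lower bound is proved at the end of the section.

\begin{lemma}[Large discrepancy]\label{aktLem}
There is $c>0$ such that, with probability tending to $1$ as $r\to\infty$, some $1$-Lipschitz function $h$ vanishing off $B_{r/2}$ satisfies $W(h)\ge cr^2\sqrt{\log r}$.
\end{lemma}

We shall see that a truncation of the stationary potential has a discrepancy of at least this order. On the other hand, the potential is sublinear after the tilt, and this forces its discrepancy to be of smaller order.

\begin{proof}[Proof of Theorem \ref{poissonThm}(1)]
Suppose that $\Psi$ is a locally optimal stationary matching. Since $\Phi$ is ergodic, we may pass to an ergodic component and assume that $\Psi$ is ergodic. Take $u,v,a$ from Lemma \ref{potLem}. The edges are not all parallel, so $\kappa=1-|a|>0$. Put
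$$k_r(z)=\tfrac\kappa2(r-|z|),\qquad f=(v+k_r)_+,\qquad g=f-(k_r)_+ .$$
The function $g$ is $3$-Lipschitz. Fix $\eta\in(0,1/2)$. By Lemma \ref{potLem}(2), almost surely for all large $r$,
\begin{equation}\label{shape}
f>0\ \text{ and }\ g=v\quad\text{on }B_{(1-\eta)r},\qquad f=g=0\quad\text{off }B_{(1+\eta)r}.
\end{equation}
All estimates below are made on this event.

\smallskip
\emph{Lower bound.}
Traverse the segment of an edge at unit speed, from red to blue. By Lemma \ref{potLem}(1), $u$ increases at rate $1$. So $v$ increases at rate at least $\kappa$, and $v+k_r$ at rate at least $\kappa/2$. Thus $f$ is non-decreasing along the edge, and it increases at rate at least $\kappa/2$ inside $B_{r/2}$.

For $h$ as in Lemma \ref{aktLem}, the function $f-\frac\kappa2h$ is therefore non-decreasing along every edge. It has bounded support, and every point lies in exactly one edge. Summing over the edges gives $W(f-\frac\kappa2h)\ge0$. Hence
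\begin{equation}\label{lower}
\P\big(W(f)\ge\tfrac{c\kappa}2\,r^2\sqrt{\log r}\,\big)\longrightarrow1 .
\end{equation}

\emph{Smoothing.}
Fix $L\ge1$, and let $\rho$ be the uniform density on $Q_L$. Put $g_1=g*\rho$, $g_2=g_1*\rho$ and $\ell=4r$. For large $r$, the functions $g,g_1,g_2$ are supported in the interior of $Q_\ell$. The variance formula gives $W((k_r)_+)=O_\P(r^2)$. Since $|g-g_2|\le5L$, we also have $|W(g-g_2)|\le5L\Phi(Q_\ell)$. Therefore
\begin{equation}\label{smooth}
W(f)=W(g_2)+O_\P(r^2).
\end{equation}

The field $\nabla(v*\rho)$ is stationary and bounded by $2$. Each component of $\nabla(v*\rho)(o)$ is $1/L$ times the difference of the averages of $v$ over two opposite sides of $Q_L$. By Lemma \ref{potLem}(2) and dominated convergence,
$$\beta_L:=\E|\nabla(v*\rho)(o)|^2\longrightarrow0\qquad(L\to\infty).$$
By \eqref{shape}, $\nabla g_1$ equals $\nabla(v*\rho)$ on $B_{(1-\eta)r-L}$ and vanishes off $B_{(1+\eta)r+L}$. In between, it is bounded by $3$. Hence
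$$\|\nabla g_1\|_2^2\le\int_{B_r}|\nabla(v*\rho)|^2+36\pi r(\eta r+L),$$
and the integral has mean $\pi r^2\beta_L$. Given $\tau\in(0,1/4)$, Markov's inequality lets us choose $\eta$ and $L$ such that
\begin{equation}\label{grad}
\limsup_{r\to\infty}\P(\|\nabla g_1\|_2>\tau r)\le\tau .
\end{equation}

\emph{Upper bound.}
We use a Fourier estimate of the kind found in \cite{BL}. For $j\in\Z^2$, let $e_j(z)=\ell^{-1}\exp(2\pi\mathrm i\,j\cdot z/\ell)\one_{Q_\ell}(z)$. On $Q_\ell$,
$$g_2=\sum_j\rho_j\langle g_1,e_j\rangle e_j,\qquad\rho_j=\prod_{m=1}^2\frac{\sin(\pi j_mL/\ell)}{\pi j_mL/\ell}.$$
The series converges uniformly, because $(\rho_j)$ and $(\langle g_1,e_j\rangle)$ are square-summable. We have $\E|W(e_j)|^2=\la$ and $|\langle g_1,e_0\rangle|\le\|g_1\|_2=O(r^2)$. So the term $j=0$ contributes $O_\P(r^2)$ to $W(g_2)$. For the other terms, the Cauchy--Schwarz inequality and Parseval's identity give
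\begin{equation}\label{cs}
|W(g_2)|\le\|\nabla g_1\|_2\,H_r^{1/2}+O_\P(r^2),\qquad H_r=\sum_{j\ne0}\frac{\ell^2\rho_j^2}{4\pi^2|j|^2}\,|W(e_j)|^2 .
\end{equation}
Since $|\rho_j|\le\min\{1,\ell/|j|\}$, we have $\E[H_r]\le Cr^2\log r$ for large $r$, where $C$ depends only on $\la$. Thus $H_r\le C\tau^{-1}r^2\log r$ with probability at least $1-\tau$.

Combining this with \eqref{smooth}, \eqref{grad} and \eqref{cs}, we find that
$$\liminf_{r\to\infty}\P\big(W(f)\le2\sqrt{C\tau}\,r^2\sqrt{\log r}\,\big)\ge1-2\tau>\tfrac12 .$$
The function $f$ and the constants $c,C,\kappa$ do not depend on $\tau$. For small $\tau$, this contradicts \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{aktLem}]
The theorem of Ajtai, Koml\'os and Tusn\'ady \cite{AKT} provides $c_1>0$ with the following property. With probability tending to $1$, every matching of $n$ red and $n$ blue independent uniform points in the unit square has total length at least $c_1\sqrt{n\log n}$.

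Put $s=r/4$, and let $N$ be the smaller of the numbers of red and blue points in $Q_s$. Then $N/s^2\to\la/2$ in probability. Select $N$ points of each colour in $Q_s$ uniformly at random. Given the two numbers, the selected points are independent and uniform. By Kantorovich duality, there is a $1$-Lipschitz function $h_0$ on $\R^2$ whose sum over the selected blue points, minus its sum over the selected red points, is their minimal matching length. We choose $h_0$ as a measurable function of the selected points, with $h_0(o)=0$. With probability tending to $1$, this difference is at least $c_1s\sqrt{N\log N}$.

Let $\omega(z)=(2s-|z|)_+$ and $h=(h_0\wedge\omega)\vee(-\omega)$. Then $h$ is $1$-Lipschitz, vanishes off $B_{r/2}$, equals $h_0$ on $Q_s$, and satisfies $|h|\le2s$. There are $O_\P(s)$ unselected points in $Q_s$, and they contribute $O_\P(s^2)$ to $W(h)$. The points outside $Q_s$ are independent of $h$. Given $h$, their contribution has mean $0$ and variance $O(s^4)$, so it is also $O_\P(s^2)$. The assertion follows.
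\end{proof}

\end{document}
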